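\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\fD}{{\mathfrak D}}
\newcommand{\ve}{\varepsilon}
\newcommand{\olambda}{\overline{\lambda}}
\newcommand{\zR}{\zeta_{\mathrm{Ruelle}}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\trf}{\operatorname{tr}^\flat}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
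\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\title{Zeta Functions of Anosov Flows:\\ an Elementary Proof of Meromorphic Continuation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Giulietti, Liverani and Pollicott that the Ruelle zeta function of a $C^\infty$ Anosov flow is meromorphic on $\bC$. The same proof gives their $C^r$ statement, in a strip at least twice as wide. Neither orientability nor transitivity is assumed. Stopping orbits at random on a Poincar\'e section expresses the zeta function exactly in terms of finitely many smooth hyperbolic maps. The determinants of these maps are then continued by means of a change of variables, an integration by parts and Fredholm's classical theorem.
\end{abstract}

\section{Introduction}

Selberg's zeta function is an Euler product over the closed geodesics of a compact hyperbolic surface, and his trace formula shows that it is entire \cite{Se}. Smale \cite{Sm} asked how much of this survives for general hyperbolic flows.

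Let $M$ be a compact connected smooth Riemannian manifold of dimension $d$. A flow $\phi_t$ on $M$ is \emph{Anosov} if there are a continuous invariant splitting $TM=E^u\oplus E^s\oplus E^c$, with $E^c$ the line of the flow, and constants $C_0,\olambda>0$ such that
\begin{equation}\label{eq:anosov}
\|D\phi_t|_{E^s}\|\le C_0e^{-\olambda t},\qquad \|D\phi_{-t}|_{E^u}\|\le C_0e^{-\olambda t}\qquad (t\ge0).
\end{equation}
We assume that $d_u=\dim E^u$ and $d_s=\dim E^s$ are positive, which excludes only the circle. Let $\cT$ be the set of closed orbits and $\cT_p$ the set of prime ones. Write $\lambda(\tau)$ for the period of $\tau\in\cT$ and $\mu(\tau)$ for its multiplicity. Ruelle's zeta function \cite{Rue} is
\[
\zR(z)=\prod_{\tau\in\cT_p}\big(1-e^{-z\lambda(\tau)}\big)^{-1}=\exp\sum_{\tau\in\cT}\frac{e^{-z\lambda(\tau)}}{\mu(\tau)}.
\]

Ruelle continued it to $\bC$ when the flow and its foliations are analytic. Rugh \cite{Rug} and Fried \cite{Fri} removed the hypothesis on the foliations. The smooth case was settled by Giulietti, Liverani and Pollicott \cite{GLP}, using resolvents on anisotropic spaces of currents over $M$ and $M\times M$. Dyatlov and Zworski \cite{DZ} gave a shorter proof for $C^\infty$ flows, based on anisotropic Sobolev spaces, propagation of singularities, radial estimates and Guillemin's trace formula. It was extended to non-orientable bundles in \cite{BWS}. A third route is the one of Rugh and Fried, who replace the flow by maps between the rectangles of a Markov partition and correct the resulting miscount of orbits as in \cite{Bo}. J\'ez\'equel and Zung \cite{JZ} carried this out for smooth flows in dimension three, using the Banach spaces of Baladi and Tsujii \cite{BT}. J\'ez\'equel \cite{Je} did so for Gevrey flows in any dimension.

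The proof given here is closest to the third route, but it needs no Markov partition. It also constructs no space of distributions and uses no spectral theory, pseudodifferential calculus, invariant manifolds or shadowing. It has two steps.

First, each time an orbit crosses a fixed section at a point $x$, we mark the crossing with probability $\rho(x)$, where $\rho$ is a smooth cutoff. The passage from one mark to the next is described by finitely many smooth maps with smooth weights. Since probabilities sum to one, every closed orbit is counted exactly once. We do not know of an earlier use of this device for zeta functions.

Second, we continue the determinant of such a family of maps. The result is a variant of theorems of Kitaev \cite{Ki} and Baladi--Tsujii \cite{BT}, and we prove it in full. From \cite{BT} we borrow the dyadic decomposition along two cones, the integration by parts, and the idea of factoring the determinant. The simplification is that one change of variables (Lemma \ref{lem:cyclic}) bounds all the traces directly. What remains is a sum over sequences of integers and the Fredholm determinant of a continuous kernel.

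Apart from textbook facts we quote two results, both stated where they are used. One is Fredholm's theorem. The other is Margulis's prime orbit theorem. It serves only for the last sentence of Theorem \ref{thm:main}, which is classical \cite{PP} and is recalled as such in the introduction of \cite{GLP}. We do not consider the further results of \cite{GLP} on contact flows, for which see also \cite{GLPe}.

In Section \ref{sec:results} we state the theorem and deduce it from two propositions. Section \ref{sec:det} proves the one on determinants and Section \ref{sec:sections} the one on Poincar\'e sections. Appendix \ref{app:entropy} contains an entropy estimate, which is needed only to locate the strip.

\section{Statement of Results}\label{sec:results}

\subsection{Some notation}

The flow is $C^r$ if $(t,x)\mapsto\phi_t(x)$ is $C^r$. We take $r\ge2$ and put
\[
k=\lfloor r\rfloor-1,\qquad m=d-1,\qquad h=h_{\mathrm{top}}(\phi_1).
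\]
If $r=\infty$, then $k$ is any positive integer. Constants $C_\#$ depend only on $d_u,d_s$. Constants $C$ may depend on the maps, weights and parameters that have been fixed. For $v=(v^u,v^s)\in\bR^{d_u}\times\bR^{d_s}=\bR^m$ let $|v|=\max\{|v^u|,|v^s|\}$, with Euclidean norms on the factors.

\begin{defn}
Let $0<\theta<1$. A real $m\times m$ matrix $A$ is \emph{$\theta$-hyperbolic} if, whenever $y=Av$,
\begin{align*}
|v^s|\le\tfrac18|v^u|\quad&\Longrightarrow\quad |y^s|\le\tfrac18|y^u|\ \text{ and }\ |v^u|\le\theta|y^u|,\\
|y^u|\le\tfrac18|y^s|\quad&\Longrightarrow\quad |v^u|\le\tfrac18|v^s|\ \text{ and }\ |y^s|\le\theta|v^s|.
\end{align*}
A $C^{k+1}$ map $F$ from an open set $\cO\subset\bR^m$ to $\bR^m$ is \emph{$\theta$-hyperbolic} if, for all $x,x'\in\cO$, the matrix $DF(x)$ is $\theta$-hyperbolic and $F(x)-F(x')=A(x-x')$ for some $\theta$-hyperbolic $A$.
\end{defn}

Both notions are stable under composition, and the $\theta$'s multiply. Taking first $v^s=0$ and then $y^u=0$, we see that a $\theta$-hyperbolic matrix factors as
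\begin{equation}\label{eq:ldu}
A=\begin{pmatrix}1&0\\P&1\end{pmatrix}\begin{pmatrix}U&0\\0&S\end{pmatrix}\begin{pmatrix}1&Q\\0&1\end{pmatrix},
\qquad \|U^{-1}\|,\|S\|\le\theta,\quad \|P\|,\|Q\|\le\tfrac18 .
\end{equation}
Put $J(A)=|\det U|\ge1$. The middle factor has $d_u$ singular values at least $\theta^{-1}$ and $d_s$ at most $\theta$. Hence
\begin{equation}\label{eq:wedge}
\|{\wedge^\ell A}\|\le C_\#\,\theta^{|\ell-d_u|}J(A),\qquad 0\le\ell\le m.
\end{equation}

\begin{defn}
A \emph{transfer operator} is a finite formal sum
\[
\cL_z\varphi=\sum_{e\in\cE}g_e(z,\cdot)\,\varphi\circ F_e ,
\]
where $F_e:\cO_e\to\bR^m$ is $\theta_e$-hyperbolic, and $z\mapsto g_e(z,\cdot)$ is an entire function with values in the $C^k$ functions from $\cO_e$ to $\nu\times\nu$ matrices that vanish outside a fixed compact set $K_e\subset\cO_e$. Write $J_e=J(DF_e)$. For $\alpha>0$ and a bounded set $\Omega\subset\bC$ define
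\begin{gather*}
\|\cL_z\|=\sum_e\sup_x\|g_e(z,x)\|,\qquad
[\cL]_{\alpha,\Omega}=\sum_e\theta_e^\alpha\sup_{z\in\Omega,\,x}\frac{\|g_e(z,x)\|}{J_e(x)},\\
\trf\cL_z=\sum_e\ \sum_{F_e(x)=x}\frac{\tr g_e(z,x)}{|\det(1-DF_e(x))|}.
\end{gather*}
\end{defn}

Products and linear combinations of transfer operators are transfer operators, and $\trf$ is linear. The terms of $\cL^n_z$ are indexed by words $w=e_1\cdots e_n$, with
\[
F_w=F_{e_n}\circ\dots\circ F_{e_1},\qquad g_w=g_{e_1}\cdot(g_{e_2}\circ F_{e_1})\cdots,\qquad \theta_w=\theta_{e_1}\cdots\theta_{e_n}.
\]
By the case $n=1$ of Lemma \ref{lem:cyclic}, a $\frac14$-hyperbolic map $F$ has at most one fixed point, and
\begin{equation}\label{eq:detJ}
|\det(1-DF)|\ge2^{-m}J(DF).
\end{equation}
Passing to a power, we find that every $\theta$-hyperbolic map has at most one fixed point, which is nondegenerate. So $\trf$ is well defined. Since \eqref{eq:detJ} applies to all but finitely many $F_w$, there is $C$ independent of $n$ and $z$ with
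\begin{equation}\label{eq:crude}
|\trf\cL_z^n|\le C\|\cL_z\|^n .
\end{equation}

\subsection{Theorems and Proofs}

\begin{thm}\label{thm:main}
Let $\phi_t$ be a $C^r$ Anosov flow, $r\ge2$. Then $\zR$ is analytic for $\Re z>h$ and extends meromorphically to
\[
\Re z>h-\frac{\olambda}2\lfloor r-1\rfloor .
\]
It has no zeros in the part of this region where $\Re z>h-\olambda$. If the flow is topologically mixing, then $z=h$ is a simple pole and is the only pole on the line $\Re z=h$.
\end{thm}

This contains \cite[Theorem 2.1]{GLP}, which has $\lfloor\frac{r-1}2\rfloor$ in place of $\lfloor r-1\rfloor$.

\begin{cor}\label{cor:smooth}
If the flow is $C^\infty$, then $\zR$ is meromorphic on $\bC$.
\end{cor}

For $\tau\in\cT$ let $P_\tau$ be the restriction of $D\phi_{\lambda(\tau)}$ to $E^u\oplus E^s$ at a point of $\tau$. Let $\epsilon(\tau)$ be the sign of $\det(P_\tau|_{E^u})$. For $0\le\ell\le m$ put
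\begin{equation}\label{eq:D}
\chi_\ell(\tau)=\frac{\epsilon(\tau)\tr(\wedge^\ell P_\tau)}{|\det(1-P_\tau)|},\qquad
\fD_\ell(z)=\exp\Big(-\sum_{\tau\in\cT}\frac{\chi_\ell(\tau)}{\mu(\tau)}e^{-z\lambda(\tau)}\Big).
\end{equation}
These are the determinants of \cite{GLP}, numbered in the opposite order. The number $\det(1-P_\tau)=\sum_\ell(-1)^\ell\tr(\wedge^\ell P_\tau)$ has sign $(-1)^{d_u}\epsilon(\tau)$, so $\sum_\ell(-1)^{\ell-d_u}\chi_\ell(\tau)=1$. Wherever the series converge absolutely, this gives the usual product formula, which goes back to \cite{Rue}:
\begin{equation}\label{eq:product}
\zR(z)=\prod_{\ell=0}^m\fD_\ell(z)^{(-1)^{\ell-d_u+1}} .
\end{equation}

The two steps described in the introduction are the following propositions. They are proved in Sections \ref{sec:sections} and \ref{sec:det} respectively.

\begin{prop}\label{prop:reduction}
Let $0\le\ell\le m$ and $0<\lambda_0<\olambda$. There is a transfer operator $\cL_z$, with $\|\cL_z\|\to0$ as $\Re z\to+\infty$, such that:
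\begin{enumerate}
\item[(a)] for $\Re z>h-|\ell-d_u|\lambda_0$ the series in \eqref{eq:D} converges absolutely and equals $\sum_{n\ge1}\frac1n\trf\cL_z^n$;
\item[(b)] if $\Omega$ is bounded and $\inf_\Omega\Re z>h-(|\ell-d_u|+\alpha)\lambda_0$, then $\sum_{n\ge1}[\cL^n]_{\alpha,\Omega}<\infty$.
\end{enumerate}
\end{prop}

\begin{prop}\label{prop:det}
Let $\cL_z$ be a transfer operator, $\Omega\subset\bC$ a bounded open set and $0<\alpha<k/2$. If $\sum_{n\ge1}[\cL^n]_{\alpha,\Omega}<\infty$, then there is a holomorphic function on $\Omega$ that equals $\exp(-\sum_{n\ge1}\frac1n\trf\cL_z^n)$ at every $z\in\Omega$ with $\|\cL_z\|<\frac12$.
\end{prop}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:reduction}(a), $\fD_\ell$ is holomorphic and non zero for $\Re z>h-|\ell-d_u|\olambda$. Apply Proposition \ref{prop:det} to rectangles $\Omega$ that satisfy the condition in (b) and reach far enough to the right. Letting $\alpha\uparrow k/2$ and $\lambda_0\uparrow\olambda$, we find that $\fD_\ell$ extends holomorphically to
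\[
\Re z>h-\big(|\ell-d_u|+\tfrac k2\big)\olambda .
\]
Analyticity of $\zR$ for $\Re z>h$ and the meromorphic extension now follow from \eqref{eq:product}. For $\Re z>h-\olambda$ the factors with $\ell\ne d_u$ have neither zeros nor poles. The remaining factor is $1/\fD_{d_u}$, which has no zeros.

Now suppose that the flow is topologically mixing. Margulis's theorem \cite{Ma,PP} says that $h>0$ and $\#\{\tau\in\cT_p:\lambda(\tau)\le T\}\sim e^{hT}/(hT)$ as $T\to\infty$. By partial summation, $N(T)=\sum_{\lambda(\tau)\le T}\lambda(\tau)/\mu(\tau)\sim e^{hT}/h$. Hence, for $z=\sigma+ib$ with $b$ fixed and $\sigma\downarrow h$,
\[
-\frac{\zR'(z)}{\zR(z)}=z\int_0^\infty N(T)e^{-zT}\,dT=\frac z{h(z-h)}+o\Big(\frac1{\sigma-h}\Big).
\]
Multiplied by $\sigma-h$, the left side tends to the order of the pole at $h+ib$. The right side tends to $1$ if $b=0$ and to $0$ otherwise.
\end{proof}

\section{Cones and determinants}\label{sec:det}

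This section proves Proposition \ref{prop:det}; the flow plays no role in it. We fix $\Omega$ and $\alpha$ and usually omit $z$. All estimates are uniform for $z\in\Omega$.

\subsection{A change of variables}

\begin{lem}\label{lem:cyclic}
Let $F_i:\cO_i\to\bR^m$, $i\in\bZ/n\bZ$, be $\frac14$-hyperbolic. Then the map
\[
\Theta(x_1,\dots,x_n)=\big(F_i(x_i)-x_{i+1}\big)_{i\in\bZ/n\bZ}
\]
is injective on $\prod_i\cO_i$. Moreover, with $A_i=DF_i(x_i)$,
\[
|\det D\Theta|=|\det(1-A_n\cdots A_1)|\ge2^{-mn}\prod_iJ(A_i).
\]
Consequently, for nonnegative integrable functions $b_i$ on $\bR^m$,
\begin{equation}\label{eq:cyclic}
\int\prod_iJ(DF_i(x_i))\,b_i\big(F_i(x_i)-x_{i+1}\big)\,dx_1\cdots dx_n\le2^{mn}\prod_i\int b_i .
\end{equation}
\end{lem}

\begin{proof}
For any $\frac14$-hyperbolic matrices $A_i$, consider the linear map $(v_i)\mapsto(y_i)$ given by $y_i=A_iv_i-v_{i+1}$. Eliminating $v_2,\dots,v_n$ shows that its determinant is $\pm\det(1-A_n\cdots A_1)$. By \eqref{eq:ldu},
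\[
U_i^{-1}y_i^u=v_i^u+Q_iv_i^s-U_i^{-1}v_{i+1}^u,\qquad
P_iy_i^u-y_i^s=v_{i+1}^s-P_iv_{i+1}^u-S_iv_i^s .
\]
The left sides are obtained from $(y_i)$ by a linear map of determinant $\pm\prod_iJ(A_i)^{-1}$. The right sides are obtained from $(v_i)$ by the identity plus an operator of norm at most $\frac12$, for the norm $\max_i|v_i|$. This last map has all its eigenvalues of modulus at least $\frac12$, which gives the lower bound.

In particular $(v_i)\mapsto(y_i)$ is injective. Since $\Theta(x)-\Theta(x')$ is the image of $x-x'$ under such a map, $\Theta$ is injective. Changing variables by $\Theta$ gives \eqref{eq:cyclic}.
\end{proof}

\subsection{Kernel estimates}

In this subsection and the next we assume that $\theta_e<\frac1{16}$ for all $e$. Consider the cones
\[
\cC_+=\{|\xi^s|\le2|\xi^u|\},\qquad \cC_-=\{|\xi^u|\le2|\xi^s|\}.
\]
Fix smooth real functions $\psi_a$ on $\bR^m$, $a\in\bZ$, such that $\supp\psi_0\subset\{|\xi|\le2\}$ and, for $a\ge1$ and $N\ge0$,
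\begin{gather*}
\psi_{\pm a}(\xi)=\psi_{\pm1}(2^{1-a}\xi),\qquad \supp\psi_{\pm a}\subset\cC_\pm\cap\{2^{a-1}\le|\xi|\le2^{a+1}\},\\
\sum_{|a|\le N}\psi_a(\xi)^2=\psi_0(2^{-N}\xi)^2,\qquad \psi_0(0)=1 .
\end{gather*}
For example, take a smooth $\vartheta$ equal to $0$ for $|\xi|\le1$ and to $\pi/2$ for $|\xi|\ge2$. Put $\psi_0=\cos\vartheta$ and $\psi_{\pm1}(\xi)=\sigma_\pm(\xi)\sin\vartheta(\xi)\cos\vartheta(\xi/2)$, where $\sigma_\pm$ are smooth off $0$, homogeneous of degree $0$, supported in $\cC_\pm$, and $\sigma_+^2+\sigma_-^2=1$.

Let $\psi_a(D)$ be convolution with $\check\psi_a(v)=\int e^{2\pi i\xi\cdot v}\psi_a(\xi)\,d\xi$. Let $\beta$ be the multiple of $(1+|v|)^{-m-1}$ with integral $1$, and put $\beta_a(v)=2^{m|a|}\beta(2^{|a|}v)$. Then $|\check\psi_a|\le C_\#\beta_a$.

\begin{lem}\label{lem:kernel}
The kernel of $\varphi\mapsto\psi_a(D)\big(g_e\cdot(\psi_b(D)\varphi)\circ F_e\big)$ can be written as
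\[
\int_{K_e}H\big(x',\,x-x',\,F_e(x')-y\big)\,dx',\qquad
\|H(x',v,v')\|\le c_{e,ab}\,J_e(x')\,\beta_a(v)\,\beta_b(v'),
\]
where
\[
c_{e,ab}=\begin{cases}C_\#\sup_{z,x}\|g_e\|/J_e&\text{if }2^{b-a}\le16\theta_e,\\[2pt]
C\,2^{-k\max\{|a|,|b|\}}&\text{otherwise.}\end{cases}
\]
\end{lem}

\begin{proof}
We drop the index $e$. The choice $H=g(x')\check\psi_a(v)\check\psi_b(v')$ settles the first case. It also settles any finite set of pairs $(a,b)$. So we may assume $2^{b-a}>16\theta$ and discard the finitely many such pairs with $b\le0\le a$. Then $\supp\psi_a\times\supp\psi_b$ lies in the closed cone
\[
\Gamma=\{(\xi,\eta):\eta\in\cC_+,\ |\eta|\ge4\theta|\xi|\}\cup\{(\xi,\eta):\xi\in\cC_-,\ |\xi|\ge4\theta|\eta|\}.
\]
Indeed, if $b>0$ and $a\ge0$, then $\eta\in\cC_+$ and $|\eta|\ge2^{b-a-2}|\xi|$. If $a<0$ and $b\le0$, then $\xi\in\cC_-$ and $|\xi|\ge2^{b-a-2}|\eta|$. If $a<0<b$, then both cone conditions hold, and one of $|\xi|,|\eta|$ is at least the other.

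We claim that $\xi\ne DF(x')^\top\eta$ on $\Gamma\setminus\{0\}$. If $\xi=DF(x')^\top\eta$, then the transpose of \eqref{eq:ldu} gives
\[
|\eta^u|\le\theta|\xi^u|+\tfrac18|\eta^s|,\qquad |\xi^s|\le\tfrac18|\xi^u|+\theta|\eta^s|.
\]
Thus $\eta\in\cC_+$ implies $|\eta|\le\frac83\theta|\xi|$, and $\xi\in\cC_-$ implies $|\xi|\le\frac83\theta|\eta|$. The claim follows.

The kernel in question is
\[
\iiint e^{2\pi i(\xi\cdot x-\eta\cdot y)}\psi_a(\xi)\psi_b(\eta)\,g(x')\,e^{2\pi i\Phi}\,dx'\,d\xi\,d\eta,\qquad\Phi=\eta\cdot F(x')-\xi\cdot x' .
\]
By the claim, the gradient $\nabla\Phi$ in $x'$ does not vanish. Integration by parts in $x'$ replaces $g$ by $\frac i{2\pi}\operatorname{div}\big(g\,\nabla\Phi/(\nabla\Phi\cdot\nabla\Phi)\big)$. We can do this $k$ times, since $g$ and $DF$ are $C^k$. The resulting amplitude $G(x',\xi,\eta)$ is smooth and homogeneous of degree $-k$ in $(\xi,\eta)$, and its derivatives in $(\xi,\eta)$ are continuous in all variables. By compactness, on $K\times\Gamma$ its derivatives of order $j$ in $(\xi,\eta)$ are bounded by $C_j(|\xi|+|\eta|)^{-k-j}$. We may now take
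\[
H(x',v,v')=\iint e^{2\pi i(\xi\cdot v+\eta\cdot v')}\psi_a(\xi)\psi_b(\eta)\,G(x',\xi,\eta)\,d\xi\,d\eta .
\]
On the support of the integrand, $|\xi|+|\eta|\ge2^{\max\{|a|,|b|\}-1}$. Rescale $\xi$ by $2^{|a|}$ and $\eta$ by $2^{|b|}$. The function $\psi_a\psi_bG$ is then supported in $\{|\xi|,|\eta|\le2\}$, and each of its derivatives is $O(2^{-k\max\{|a|,|b|\}})$. Its Fourier transform is therefore $O(2^{-k\max\{|a|,|b|\}}\beta\otimes\beta)$. Undoing the scaling and using $J\ge1$ proves the lemma.
\end{proof}

Put $L_{ab}=\psi_a(D)\cL\psi_b(D)$ and $c_{ab}=2^m\sum_ec_{e,ab}$. For a sequence $\mathbf a=(a_0,\dots,a_n)$ of integers let
\[
L_{\mathbf a}=L_{a_0a_1}\cdots L_{a_{n-1}a_n},\qquad c_{\mathbf a}=c_{a_0a_1}\cdots c_{a_{n-1}a_n}.
\]
Call $\mathbf a$ \emph{closed} if $a_0=a_n$. The kernel of $L_{\mathbf a}$ has a smooth compactly supported Fourier transform, so it is a Schwartz function. We set $\Tr L_{\mathbf a}=\int\tr L_{\mathbf a}(x,x)\,dx$.

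\begin{lem}\label{lem:paths}
We have $\iint\|L_{\mathbf a}(x,y)\|\,dx\,dy\le Cc_{\mathbf a}$, with $C$ independent of $n$ and $\mathbf a$. If $\mathbf a$ is closed, then $|\Tr L_{\mathbf a}|\le\nu c_{\mathbf a}$. Moreover,
\begin{equation}\label{eq:trace}
\trf\cL^n=\lim_{N\to\infty}\ \sum_{\mathbf a\text{ closed},\ |a_i|\le N}\Tr L_{\mathbf a}.
\end{equation}
\end{lem}

\begin{proof}
Expand $L_{\mathbf a}$ over words $e_1\cdots e_n$ and insert Lemma \ref{lem:kernel}. Call $x_i$ the variable $x'$ of the $i$th factor, and integrate out all the other variables. For the trace, each word contributes at most $\nu\prod_ic_{e_i,a_{i-1}a_i}$ times the integral in \eqref{eq:cyclic}, with $b_i=\beta_{a_i}*\beta_{a_i}$. These functions have integral $1$, which gives the bound on the trace.

For the $L^1$ norm we get the same integral, over $\prod_iK_{e_i}$, but without the factor $b_n$. We may take for $b_n$ the indicator of a fixed ball containing all the sets $F_e(K_e)-K_{e'}$, and apply \eqref{eq:cyclic} again.

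Finally, let $\delta_N=\sum_{|a|\le N}\check\psi_a*\check\psi_a$. This is an approximate identity, as its Fourier transform is $\psi_0(2^{-N}\xi)^2$. The sum in \eqref{eq:trace} equals
\[
\sum_{e_1,\dots,e_n}\int\tr\big(g_{e_1}(x_1)\cdots g_{e_n}(x_n)\big)\prod_{i\in\bZ/n\bZ}\delta_N\big(F_{e_i}(x_i)-x_{i+1}\big)\,dx_1\cdots dx_n .
\]
After the change of variables $\Theta$, each term is the integral of $\delta_N^{\otimes n}$ against a continuous compactly supported function. It tends to the value of that function at $0$. By Lemma \ref{lem:cyclic}, this value is the contribution of the word $e_1\cdots e_n$ to $\trf\cL^n$.
\end{proof}

\subsection{A Fredholm determinant}

We use Fredholm's theorem \cite{Fre} in the following form. Let $\cK$ be a continuous kernel on a compact space with a finite measure, depending holomorphically on parameters in the supremum norm. Then
\[
\det(1-\cK)=\sum_{j\ge0}\frac{(-1)^j}{j!}\int\det\big(\cK(\xi_p,\xi_q)\big)_{p,q\le j}\,d\xi_1\cdots d\xi_j
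\]
converges and is holomorphic in the parameters. When $\sup|\cK|$ is small, it equals $\exp(-\sum_{j\ge1}\frac1j\Tr\cK^j)$.

\begin{lem}\label{lem:small}
There is $c_*>0$, depending only on $\alpha,d_u,d_s$, with the following property. If all $\theta_e<\frac1{16}$ and $[\cL]_{\alpha,\Omega}\le c_*$, then the function
\[
\Delta(z,\omega)=\exp\Big(-\sum_{n\ge1}\frac{\omega^n}n\trf\cL_z^n\Big),
\]
defined for small $\omega$, extends holomorphically to $\Omega\times\{|\omega|<2\}$.
\end{lem}

\begin{proof}
Put $\tilde c_{ab}=2^{\alpha(b-a)}c_{ab}$, so that $\tilde c_{\mathbf a}=2^{\alpha(a_n-a_0)}c_{\mathbf a}$. The two cases of Lemma \ref{lem:kernel} give $\tilde c_{ab}\le c'_{b-a}+c''_{ab}$, where
\[
c'_j=C_\#\,2^{\alpha j}\sum_{e:\ 2^j\le16\theta_e}\sup\frac{\|g_e\|}{J_e},\qquad
c''_{ab}=C\,2^{-(k-2\alpha)\max\{|a|,|b|\}}.
\]
We have $c'_j=0$ for $j\ge0$, and
\[
\sum_jc'_j\le C_\#\frac{16^\alpha}{1-2^{-\alpha}}\,[\cL]_{\alpha,\Omega}\le\frac14
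\]
for a suitable choice of $c_*$. Since $k>2\alpha$, the sum of all the $c''_{ab}$ is finite. Choose $N$ such that the part of this sum with $\max\{|a|,|b|\}>N$ is at most $\frac14$. Call an index $a$ \emph{low} if $|a|\le N$ and \emph{high} otherwise. Then for every $a$
\begin{equation}\label{eq:rows}
\sum_b\tilde c_{ab}\le C,\qquad\sum_{b\text{ high}}\tilde c_{ab}\le\tfrac12 .
\end{equation}

A closed sequence has a step $(a,b)$ with $b\ge a$, and at that step $\tilde c_{ab}\le c''_{ab}$. Sum over the $n$ possible positions of this step and over its two indices, and bound the other $n-1$ steps by \eqref{eq:rows}. This gives
\[
\sum_{\mathbf a\text{ closed}}c_{\mathbf a}\le nC^n,\qquad
\sum_{\mathbf a\text{ closed, all }a_i\text{ high}}c_{\mathbf a}\le n2^{-n}.
\]
By Lemma \ref{lem:paths}, the series $\trf\cL^n=\sum_{\mathbf a\text{ closed}}\Tr L_{\mathbf a}$ converges absolutely. Write it as $t_n^{\rm high}+t_n^{\rm low}$, where the first part collects the sequences with only high indices. Then $\sum_n\omega^nt_n^{\rm high}/n$ is holomorphic on $\Omega\times\{|\omega|<2\}$.

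We cut the remaining sequences at their low indices. For low $a,b$ define
\[
\cK_{ab}=\sum_{n\ge1}\omega^n\sum_{a_1,\dots,a_{n-1}\text{ high}}L_{(a,a_1,\dots,a_{n-1},b)} .
\]
By \eqref{eq:rows} and Lemma \ref{lem:paths}, the $L^1$ norms of the kernels in the inner sum add up to at most $C2^{-n}$. Conjugate by the Fourier transform, which preserves products and traces. The series then converges in the supremum norm, locally uniformly on $\Omega\times\{|\omega|<2\}$. So $\cK=(\cK_{ab})$ becomes a continuous kernel on finitely many copies of $\{|\xi|\le2^{N+1}\}$. It is holomorphic in $(z,\omega)$ and is $O(|\omega|)$ for small $\omega$.

Consider the closed sequences of length $n$ in which exactly $j\ge1$ of $a_0,\dots,a_{n-1}$ are low. By cyclicity of the trace, those with $a_0$ low contribute the fraction $j/n$ of the total. Hence $\sum_n\omega^nt_n^{\rm low}/n=\sum_j\Tr\cK^j/j$ for small $\omega$, that is,
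\[
\Delta(z,\omega)=\exp\Big(-\sum_{n\ge1}\frac{\omega^n}nt_n^{\rm high}\Big)\det(1-\cK).
\]
Both factors are holomorphic on $\Omega\times\{|\omega|<2\}$.
\end{proof}

\subsection{Passing to long times}

The hypothesis of Proposition \ref{prop:det} makes only high powers of $\cL$ small. We remove the low powers with a truncated Weierstrass primary factor, as one does for regularized determinants.

\begin{proof}[\bf Proof of Proposition \ref{prop:det}]
Choose $N$ such that $\max_e\theta_e^N<\frac1{16}$ and $\sum_{n\ge N}[\cL^n]_{\alpha,\Omega}\le c_*$. Let $R=1+\sup_\Omega\|\cL_z\|$. The entire function $\exp(\sum_{1\le n<N}X^n/n)$ has no zeros, so it has a Taylor polynomial $p$ of degree at least $N$ with no zeros in $|X|\le2R$. Comparison with $\exp(\sum_{n\ge1}X^n/n)=\sum_{n\ge0}X^n$ shows that the coefficients of $p$ lie in $[0,1]$ and equal $1$ in degrees below $N$. Therefore
\[
(1-X)p(X)=1-\sum_{n\ge N}\gamma_nX^n,\qquad \log p(X)=\sum_{n\ge1}\gamma_n'X^n,
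\]
where the first sum is finite, $|\gamma_n|\le1$ and $\gamma_n'=O((2R)^{-n})$.

The transfer operator $\cM=\sum_n\gamma_n\cL^n$ satisfies the hypotheses of Lemma \ref{lem:small}. Let $\Delta$ be the function that the lemma provides for $\cM$. By \eqref{eq:crude},
\[
\Delta(z,1)\exp\Big(-\sum_{n\ge1}\gamma_n'\trf\cL_z^n\Big)
\]
is holomorphic on $\Omega$. We show that it is the required function.

If $\|\cL_z\|<\frac12$, then $\|\cM_z\|\le\sum_n|\gamma_n|\|\cL_z\|^n<1$, so $\Delta(z,1)=\exp(-\sum_j\frac1j\trf\cM_z^j)$. In the identity
\[
\sum_{n\ge1}\frac{X^n}n=\sum_{j\ge1}\frac1j\Big(\sum_n\gamma_nX^n\Big)^j+\sum_{n\ge1}\gamma_n'X^n
\]
we may replace each $X^n$ by $\trf\cL_z^n$, since all the sums converge absolutely by \eqref{eq:crude}. This gives the claim.
\end{proof}

\section{Poincar\'e sections and marked orbits}\label{sec:sections}

This section proves Proposition \ref{prop:reduction}. Fix $\ell$ and $\lambda_0<\lambda_1<\olambda$.

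\subsection{The section and its return maps}

There are a finite disjoint union $\Sigma$ of open $C^r$ discs transverse to the flow, a function $\rho\in C_c^r(\Sigma,[0,1])$ and times $0<t_0<t_1$ such that:
\begin{enumerate}
\item[(i)] $(t,x)\mapsto\phi_tx$ maps $(-t_0,t_0)\times\Sigma$ diffeomorphically onto an open set, so that the crossings of $\Sigma$ by an orbit are at least $t_0$ apart in time;
\item[(ii)] every orbit segment of length $t_1$ meets $\{\rho=1\}$.
\end{enumerate}
To see this, cover $M$ by finitely many flow boxes around compact transverse discs, and make the discs disjoint one at a time. An orbit meets the discs already treated at isolated times. So each point of the next disc has a small disc around it that a short flow time moves off them. Replace the next disc by finitely many such small discs, moved by distinct short times. At the end, enlarge all the discs slightly to get $\Sigma$, and let $\rho=1$ on the discs before enlargement.

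We identify $\Sigma$ with an open subset of $\bR^m$, and $T_x\Sigma$ with $E^u\oplus E^s$ by projection along the flow. On $E^s$ we use the continuous Euclidean norm $(\int_0^\infty e^{2\lambda_1t}\|D\phi_tv\|^2dt)^{1/2}$, and on $E^u$ its analogue for negative times. In these norms \eqref{eq:anosov} holds with $C_0=1$ and $\lambda_1$ in place of $\olambda$.

The set
\[
Y=\{(x,t):\ x\in\supp\rho,\ \phi_tx\in\supp\rho,\ t_0\le t\le t_1\}
\]
is compact. By (i), each $(x,t)\in Y$ determines a $C^r$ \emph{return time} $T$, with $T(x)=t$ and $\phi_{T(y)}y\in\Sigma$. It is defined for $y$ in a ball around $x$ whose radius does not depend on $(x,t)$.

Cover $\supp\rho$ by finitely many balls $B_i\subset\Sigma$, $i\in I$, of small radius $\delta$ and with centres in $\supp\rho$. An \emph{edge} from $i$ to $j$ is a triple $e=(i,j,T_e)$, where $T_e$ is the restriction to $B_i$ of the return time of some $(x,t)\in Y$ with $x\in B_i$ and $\phi_tx\in B_j$. Two such functions on $B_i$ either coincide or differ everywhere by at least $t_0$. Hence the set $\cE$ of edges is finite. Put $f_e(y)=\phi_{T_e(y)}y$ for $y\in B_i$.

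Let $\kappa_i$ be a linear map taking $E^u$ and $E^s$ at the centre of $B_i$ isometrically onto $\bR^{d_u}\times\{0\}$ and $\{0\}\times\bR^{d_s}$. Define
\[
F_e=\kappa_j\circ f_e\circ\kappa_i^{-1}\quad\text{on }\cO_e=\kappa_iB_i,\qquad \theta_e=e^{-\lambda_0\sup T_e}.
\]
As $\delta\to0$, we have $T_e=t+o(1)$, and $DF_e$ stays within $o(1)$ of a fixed block diagonal matrix $\operatorname{diag}(U,S)$ with $\|U^{-1}\|,\|S\|\le e^{-\lambda_1t}$. This holds uniformly in $e$, because $Y$ is compact and the splitting is continuous and invariant. Since $t\ge t_0$ and $\lambda_0<\lambda_1$, we can fix $\delta$ so small that every matrix this close to $\operatorname{diag}(U,S)$ is $\theta_e$-hyperbolic. This includes the averages of $DF_e$ over segments of the convex set $\cO_e$. Thus $F_e$ is $\theta_e$-hyperbolic.

\subsection{Marked orbits}

Write $\rho=\sum_i\rho_i$ with $0\le\rho_i\in C_c^r(B_i)$. Choose $\hat\rho_i\in C_c^r(B_i,[0,1])$ equal to $1$ on $\supp\rho_i$. We mark the crossings of $\Sigma$ by an orbit independently at random. A crossing at $x$ is marked with the label $i$ with probability $\rho_i(x)$, and is left unmarked with probability $1-\rho(x)$. For an edge $e$ from $i$ to $j$ and $x\in B_i$ put
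\[
p_e(x)=\hat\rho_i(x)\,\rho_j(f_ex)\prod_{0<t<T_e(x),\ \phi_tx\in\Sigma}\big(1-\rho(\phi_tx)\big).
\]
This function belongs to $C_c^r(B_i)$. Indeed, as $x$ varies the crossings move in a $C^r$ way, and they can appear or disappear only outside $\supp\rho$, where the corresponding factor is $1$.

Without the factor $\hat\rho_i(x)$, the number $p_e(x)$ is the probability that the first mark after $x$ occurs at time $T_e(x)$ and has label $j$. These events are disjoint for distinct edges from $i$. Hence
\begin{equation}\label{eq:stochastic}
\sum_{e\text{ from }i}p_e(x)\le1\qquad(x\in B_i).
\end{equation}

A \emph{path} is a word $w=e_1\cdots e_n$ in which each edge starts where the previous one ends. It is \emph{closed} if it ends where it starts. With $x_0=x$ and $x_l=f_{e_l}(x_{l-1})$, put
\[
f_w(x)=x_n,\qquad T_w(x)=\sum_{l=1}^nT_{e_l}(x_{l-1}),\qquad p_w(x)=\prod_{l=1}^np_{e_l}(x_{l-1}).
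\]
We set $p_w(x)=0$ where these are not defined. If $w$ is closed, $f_wx=x$ and $p_w(x)>0$, then $x$ lies on a closed orbit $\tau(w,x)\in\cT$ of period $T_w(x)$.

\begin{lem}\label{lem:count}
For every $\tau\in\cT$,
\[
\sum_{n\ge1}\frac1n\sum_{\substack{(w,x):\ |w|=n\\ \tau(w,x)=\tau}}p_w(x)=\frac1{\mu(\tau)} .
\]
\end{lem}

\begin{proof}
Parametrize $\tau$ by $\bR/\lambda(\tau)\bZ$ and mark its finitely many crossing times at random. By (ii), a marking of positive probability has at least one mark, and its consecutive marks are at most $t_1$ apart. So each pair of consecutive marks, with their labels, determines an edge.

A marking with $n$ marks, together with the choice of one of them as a starting point, thus determines a pair $(w,x)$ with $|w|=n$ and $\tau(w,x)=\tau$. Its probability is $p_w(x)$, since all the factors $\hat\rho_i$ equal $1$. Each such pair $(w,x)$ arises exactly $\mu(\tau)$ times, once for each time at which $\tau$ passes through $x$. The factor $1/n$ cancels the choice of starting point. So $\mu(\tau)$ times the left side is the total probability of all markings, which is $1$.
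\end{proof}

\subsection{The transfer operator}

Orient $E^u$ over each disc of $\Sigma$. Let $\epsilon_e=\pm1$ according as $Df_e$ preserves or reverses this orientation. Let $\mathsf E_{ij}$, $i,j\in I$, be the matrix units. For an edge $e$ from $i$ to $j$ define
\[
g_e(z,\kappa_ix)=\epsilon_e\,p_e(x)\,e^{-zT_e(x)}\ \mathsf E_{ij}\otimes\wedge^\ell DF_e(\kappa_ix)^\top .
\]
The pairs $(F_e,g_e)$ define a transfer operator $\cL_z$. We also put, for real $\sigma$,
\[
Z_n(\sigma)=\sum_{\text{paths }w,\ |w|=n}\ \sup_x\,p_w(x)e^{-\sigma T_w(x)} .
\]
Lemma \ref{lem:entropy} shows that $\sum_nZ_n(\sigma)<\infty$ for $\sigma>h$.

\begin{proof}[\bf Proof of Proposition \ref{prop:reduction}]
Since $T_e\ge t_0$, we have $\|\cL_z\|\to0$ as $\Re z\to+\infty$. The weight $g_w$ vanishes unless $w$ is a path. For a path from $i$ to $j$, the chain rule gives
\[
g_w(z,\kappa_ix)=\epsilon_{e_1}\cdots\epsilon_{e_n}\,p_w(x)\,e^{-zT_w(x)}\ \mathsf E_{ij}\otimes\wedge^\ell DF_w(\kappa_ix)^\top .
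\]
Now $\theta_w\le e^{-\lambda_0T_w(x)}$, so \eqref{eq:wedge} yields
\[
[\cL^n]_{\alpha,\Omega}\le C_\#\,Z_n\big(\textstyle\inf_\Omega\Re z+(|\ell-d_u|+\alpha)\lambda_0\big).
\]
This proves (b).

Only closed paths contribute to the flat trace. If $\tau=\tau(w,x)$, then $DF_w(\kappa_ix)$ is conjugate to $P_\tau$, and $\epsilon_{e_1}\cdots\epsilon_{e_n}=\epsilon(\tau)$. Therefore
\[
\trf\cL_z^n=\sum_{(w,x):\ |w|=n}p_w(x)\,\chi_\ell(\tau(w,x))\,e^{-zT_w(x)} .
\]
Each $w$ has at most one fixed point. By \eqref{eq:wedge} and \eqref{eq:detJ}, $|\chi_\ell(\tau(w,x))|\le C_\#\theta_w^{|\ell-d_u|}$ when $n$ is large. So the absolute values of the terms add up to at most $C_\#Z_n(\Re z+|\ell-d_u|\lambda_0)$ for large $n$. For $\Re z>h-|\ell-d_u|\lambda_0$ we may thus group the terms of $\sum_n\frac1n\trf\cL_z^n$ according to $\tau(w,x)$. Lemma \ref{lem:count} then gives (a).
\end{proof}

\appendix
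\section{Topological entropy and growth of paths}\label{app:entropy}

We need one consequence of the definition of $h$. For $\ve,\eta>0$ there is $C$ such that, for every integer $T\ge1$, there is a set $S_T\subset M$ of at most $Ce^{(h+\ve)T}$ points with this property: every orbit segment $(\phi_tx)_{0\le t\le T}$ stays within $\eta$ of $(\phi_ty)_{0\le t\le T}$ for some $y\in S_T$. As in \cite[Section 3]{BT}, we deal with the zeros of the weights by adding a small constant to them.

\begin{lem}\label{lem:entropy}
If $\sigma>h$, then $Z_n(\sigma)$ decays exponentially in $n$.
\end{lem}

\begin{proof}
Fix $0<\ve<\sigma-h$, and let $\eta$ be small in terms of $\ve$. For each path $w=e_1\cdots e_n$ with $p_w\not\equiv0$, choose a point $x$ at which $p_we^{-\sigma T_w}$ is maximal. Let $0=s_0<\dots<s_n$ be the times at which its orbit reaches $x_0,\dots,x_n$. Assign to $w$ the integer $T=\lceil s_n\rceil\ge nt_0$ and a point $y\in S_T$ whose orbit stays within $\eta$ of that of $x$ up to time $T$.

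The points $x_l$ lie in a fixed compact subset of $\Sigma$. So the orbit of $y$ crosses $\Sigma$ at times $s_l+O(\eta)$, at points $y_l=x_l+O(\eta)$, and $y_0$ depends only on $y$. For small $\eta$, the point $y_{l-1}$ lies in the domain of $f_{e_l}$, and $T_{e_l}(y_{l-1})=s_l-s_{l-1}+O(\eta)$. Crossing times are at least $t_0$ apart, so $y_l=f_{e_l}(y_{l-1})$. By uniform continuity,
\[
p_w(x)\le\prod_{l=1}^n\big(p_{e_l}(y_{l-1})+\ve\big).
\]
Now fix $(T,y)$ and sum over the paths assigned to it, first over $e_n$, then over $e_{n-1}$, and so on. By \eqref{eq:stochastic} the result is at most $\#I\,(1+\ve\,\#\cE)^n$. Therefore
\[
Z_n(\sigma)\le C(1+\ve\,\#\cE)^n\sum_{T\ge nt_0}e^{(h+\ve-\sigma)T}\le C\Big((1+\ve\,\#\cE)\,e^{(h+\ve-\sigma)t_0}\Big)^n .
\]
The last bracket is less than $1$ when $\ve$ is small.
\end{proof}

\begin{rmk}
Corollary \ref{cor:smooth} does not need this appendix. The trivial bound $Z_n(\sigma)\le(\#\cE\,e^{-\sigma t_0})^n$ for $\sigma\ge0$ gives the lemma with $t_0^{-1}\log\#\cE$ in place of $h$, and this number does not depend on $k$.
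\end{rmk}

\begin{thebibliography}{99}
\footnotesize

\bibitem{BT} V. Baladi and M. Tsujii, \emph{Dynamical determinants and spectrum for hyperbolic diffeomorphisms}, Contemp. Math. \textbf{469} (2008), 29--68.

\bibitem{BWS} Y. Borns-Weil and S. Shen, \emph{Dynamical zeta functions in the nonorientable case}, Nonlinearity \textbf{34} (2021); arXiv:2007.08043.

\bibitem{Bo} R. Bowen, \emph{Symbolic dynamics for hyperbolic flows}, Amer. J. Math. \textbf{95} (1973), 429--460.

\bibitem{DZ} S. Dyatlov and M. Zworski, \emph{Dynamical zeta functions for Anosov flows via microlocal analysis}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016), 543--577.

\bibitem{Fre} I. Fredholm, \emph{Sur une classe d'\'equations fonctionnelles}, Acta Math. \textbf{27} (1903), 365--390.

\bibitem{Fri} D. Fried, \emph{Meromorphic zeta functions for analytic flows}, Comm. Math. Phys. \textbf{174} (1995), 161--190.

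\bibitem{GLP} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions}, Ann. of Math. \textbf{178} (2013), 687--773; arXiv:1203.0904.

\bibitem{GLPe} P. Giulietti, C. Liverani and M. Pollicott, \emph{Anosov flows and dynamical zeta functions (Errata)}, arXiv:2203.04917.

\bibitem{Je} M. J\'ez\'equel, \emph{Bound on the number of Ruelle resonances for Gevrey hyperbolic flows}, arXiv:2604.13702.

\bibitem{JZ} M. J\'ez\'equel and J. Zung, \emph{Zeta functions and the Fried conjecture for smooth pseudo-Anosov flows}, arXiv:2409.17014.

\bibitem{Ki} A. Yu. Kitaev, \emph{Fredholm determinants for hyperbolic diffeomorphisms of finite smoothness}, Nonlinearity \textbf{12} (1999), 141--179.

\bibitem{Ma} G. A. Margulis, \emph{On Some Aspects of the Theory of Anosov Systems}, Springer, Berlin, 2004.

\bibitem{PP} W. Parry and M. Pollicott, \emph{An analogue of the prime number theorem for closed orbits of Axiom A flows}, Ann. of Math. \textbf{118} (1983), 573--591.

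\bibitem{Rue} D. Ruelle, \emph{Zeta-functions for expanding maps and Anosov flows}, Invent. Math. \textbf{34} (1976), 231--242.

\bibitem{Rug} H. H. Rugh, \emph{Generalized Fredholm determinants and Selberg zeta functions for Axiom A dynamical systems}, Ergodic Theory Dynam. Systems \textbf{16} (1996), 805--819.

\bibitem{Se} A. Selberg, \emph{Harmonic analysis and discontinuous groups in weakly symmetric Riemannian spaces with applications to Dirichlet series}, J. Indian Math. Soc. \textbf{20} (1956), 47--87.

\bibitem{Sm} S. Smale, \emph{Differentiable dynamical systems}, Bull. Amer. Math. Soc. \textbf{73} (1967), 747--817.

\end{thebibliography}

\end{document}
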